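\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ts}{\mathsf t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Non-Round Embedded $S^3$ Self-Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\RR^4$ contains infinitely many non-congruent embedded self-shrinkers diffeomorphic to $S^3$.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface $\Sigma\subset\RR^{n+1}$ is called a self-shrinker when its mean curvature vector and its position vector are related by
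\begin{equation}\label{ss}
\vec H=-\tfrac12x^\perp .
\end{equation}
Equivalently, $\Sigma$ is a critical point of the Gaussian area $\int_\Sigma e^{-|x|^2/4}$. These hypersurfaces move by homotheties under mean curvature flow, and by the work of Huisken~\cite{Hu} they are the models for its singularities. The basic compact example is the round sphere of radius $\sqrt{2n}$. We prove that for $n=3$ it is not the only embedded one of its topological type.

\begin{theorem}\label{thm}
For every sufficiently large integer $k$ there is a smooth embedding $S^3\to\RR^4$ whose image $\Sigma_k$ satisfies~\eqref{ss} and is not round. As $k\to\infty$, the $\Sigma_k$ converge as varifolds to the sphere of radius $\sqrt6$ with multiplicity three, and $\max_{\Sigma_k}|A|\to\infty$. In particular, infinitely many of them are pairwise non-congruent.
\end{theorem}

A self-shrinking $S^n$, $n\ge2$, is round if it is mean-convex (Huisken~\cite{Hu}), or if it is embedded and rotationally symmetric (Kleene and M{\o}ller~\cite{KM}). Drugan~\cite{D} constructed a non-round immersed one, Drugan and Kleene~\cite{DK} constructed infinitely many, and Brendle~\cite{B} proved that an embedded $S^2$ self-shrinker in $\RR^3$ is round. Drugan, Lee, and Nguyen~\cite{DLN} then asked whether the same is true of $S^3$ in $\RR^4$. Uniqueness in all dimensions is recorded as an open conjecture in~\cite{CLW}. Theorem~\ref{thm} answers the question negatively, in the first dimension not covered by Brendle's theorem. The compact embedded examples in $\RR^4$ of Angenent~\cite{A}, McGrath~\cite{Mc}, and Kapouleas and Zou~\cite{KZ} all have infinite fundamental group. The parallel question for minimal hyperspheres in round spheres was answered by Hsiang~\cite{Hs} and his successors (see~\cite{QWZ}) with the help of continuous symmetry groups. We impose only a finite group.

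The idea of the proof is to take three nearby copies of the round sphere, and to join the first to the second along a closed curve $K_1$, and the second to the third along a closed curve $K_2$. The necks are modeled on the product of a catenoid with a line. If $K_1\cup K_2$ is a Hopf link, the result is a $3$-sphere. We describe the sheets by singular solutions of the linearized equation, as in the linearized doubling method of Kapouleas~\cite{K} and Kapouleas and McGrath~\cite{KMc}. For stackings with necks at points, see Traizet~\cite{T} and Shao and Zou~\cite{SZ}.

In Section~\ref{match} we find the conditions that the curves must satisfy, and in Section~\ref{link} we solve them. The two curves are coils of opposite handedness, with about $k$ turns each, lying near a common torus. They oscillate rapidly through one another, and a homoclinic orbit of a two-body problem lets them cross in the pattern of a Hopf link. In Section~\ref{connect} we build approximate solutions of arbitrarily high order, and in Section~\ref{jacobi} we study their Jacobi operators.

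Since the catenoid is unstable, each neck carries a rapidly oscillating mode whose eigenvalue may be arbitrarily small. This resonance, and the use of high order approximations, are familiar from the work of Mazzeo and Pacard~\cite{MP} and Mahmoudi, Mazzeo, and Pacard~\cite{MMP}, where it is avoided by varying a continuous parameter. We have no such parameter. In Section~\ref{proof} we show instead that the Gaussian area is negative definite at fourth order on the resonant modes, and this finishes the proof. Two explicit computations are placed in the appendix. Both can be checked by hand.

\section{The Matching Conditions}\label{match}

Write the points of $\RR^4\setminus\{0\}$ as $\sqrt6e^hX$, with $X$ in the unit sphere $S^3\subset\mathbb C^2$. The Gaussian area is then a constant multiple of
\[
\cF(\Sigma)=\int_\Sigma e^{3h-\frac32(e^{2h}-1)},
\]
computed in the product metric of $S^3\times\RR$. Let $H$ be the weighted mean curvature and $J$ its linearization, with signs chosen so that $\cF''=-J$ at a critical point. On $\{h=0\}$ we have $J=L:=\Delta+6$. This operator is invertible, and the solution of $LG=2\pi\delta$ is
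\[
G(d)=-\frac{\sin(\sqrt7(\pi-d))}{2\sin(\sqrt7\pi)\sin d}=-\frac1{2d}+O(1).
\]

Everything below is invariant under complex conjugation and under multiplication by $e^{2\pi i/k}$. The real rotations of $\mathbb C^2$ commute with these maps, and we denote their generator by $Y$. The necks will have size $\tau=e^{-\Lambda}$, with $\Lambda$ comparable to $k$. We write $a\lesssim b$, or $a=O^*(b)$, if $|a|\le k^Cb$ with $C$ independent of $k$. Thus $|\log\tau|\lesssim1$, and any positive power of $\tau$ absorbs these factors. The symbol $O$ keeps its usual meaning.

A \emph{configuration} $P$ consists of disjoint closed curves $K_1,K_2\subset S^3$ and positive functions $t=t_i$ on them. It is \emph{tame} if the curves have length $\lesssim1$ and reach $\gtrsim1$, if $t$ is comparable to $\tau$, and if each derivative of the curves and of $t/\tau$ with respect to arclength $s$ is $\lesssim1$. A variation $\tilde P=(\delta t,\gamma)$, with $\gamma$ normal to the curves, has norms $\|\tilde P\|_j=\|\delta t/\tau\|_{C^j}+\|\gamma\|_{C^j}$. Near $K_i$ we use tubular coordinates $(s,y)$, with $y=re^{i\phi}$, and $\kappa$ is the curvature vector of $K_i$ in $S^3$.

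\subsection{The sheets and the necks}

Put $\psi_i=\int_{K_i}Gt\,ds$. To first order, the three sheets will be the graphs of
\[
u_1=-\psi_1,\qquad u_2=\psi_1-\psi_2,\qquad u_3=\psi_2 .
\]
Near $K_i$ the mean $\frac12(u_i+u_{i+1})$ is smooth, and we let $m(s)$ be its value on $K_i$. The Laplacian begins with $\Delta_y+\partial_s^2-\kappa\cdot\nabla_y$, so
\begin{equation}\label{outer}
\tfrac12(u_{i+1}-u_i)=t\log r+a_0(s)+\tfrac t2(\kappa\cdot y)\log r+a_1(s)\cdot y+O^*(\tau r^2|\log r|).
\end{equation}

In the coordinates $(y/t,(h-m)/t)$, the neck will be a normal graph over the catenoid $(e^{i\phi}\cosh z,z)$. Its normal is $(-e^{i\phi}\sech z,\tanh z)$, and its Jacobi operator is
\[
J_0=\sech^2z\,(\partial_z^2+\partial_\phi^2+2\sech^2z).
\]
For each angular mode $l$, there is one odd and one even solution of $J_0v=0$. They are $\tanh z$ and $z\tanh z-1$ for $l=0$, and $\sinh z+z\sech z$ and $\sech z$ for $l=1$. For $l\ge2$ both grow like $e^{l|z|}$. The operator $J_0$ has exactly one positive eigenvalue $\omega^2$. Its eigenfunction $\Psi(z)>0$ is even and decays exponentially in $\cosh z$.

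Bending the neck along $K_i$ creates the mean curvature $\kappa\cdot\nu$. It is cancelled by the normal graph of $t(\kappa\cdot e^{i\phi})F(z)$, where
\[
F''-F+2F\sech^2z=\cosh z,\qquad F(0)=F'(0)=0 .
\]
Then $(F\cosh z)'=z\cosh^2z$, so $F=\frac14e^z(z-\frac12)+o(1)$ as $z\to\infty$. The half-distance between the two ends of the neck is therefore asymptotic to $t\log\frac{2r}t+\frac t2(\kappa\cdot y)(\log\frac{2r}t-\frac12)$. Comparing with~\eqref{outer}, we define the \emph{mismatch} $M=(M_0,M_1)$ by
\[
M_0=a_0-t\log\tfrac2t,\qquad M_1=a_1-\tfrac t2\kappa\left(\log\tfrac2t-\tfrac12\right).
\]

\subsection{The energy of a configuration}

Let $\rho=e^{-\delta k}$, where $\delta>0$ is a small constant chosen in Section~\ref{link}. With $D$ the chordal distance, put $G_\rho=G+\frac1{2D}-\frac12(D^2+\rho^2)^{-1/2}$ and
\[
\cE(P)=\sum_i\iint_{K_i\times K_i}G_\rho\,t\,t-\iint_{K_1\times K_2}G\,t\,t+\int t^2\left(\log\frac t{2\rho}-\frac12\right)ds.
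\]
An integral in $ds$ with no domain is taken over $K_1\cup K_2$. For a pair $\xi=(\xi_0,\xi_1)$, consisting of a function and a normal field, set
\[
\langle\xi,\tilde P\rangle=2\int\big(\xi_0(\delta t-t\kappa\cdot\gamma)+t\,\xi_1\cdot\gamma\big)\,ds .
\]

\begin{claim}\label{var}
If $P$ is tame, then $d\cE(\tilde P)=\langle M^\rho,\tilde P\rangle$ with $M^\rho=M+O^*(\rho\tau)$. This estimate may be differentiated in $s$ and in $P$, with a loss of finitely many derivatives.
\end{claim}

\begin{proof}
The squared distance from $(0,y)$ to the point of $K_i$ with parameter $s$ is $s^2(1-\kappa\cdot y)+r^2$, up to terms of fourth order. So $\rho$ plays the role of $r$ in the singular part of the potential. If $G_\rho$ is used in $\psi_i$, the value and normal gradient of the left side of~\eqref{outer} on $K_i$ become $t\log\rho+a_0$ and $\frac t2\kappa\log\rho+a_1$, up to $O^*(\rho\tau)$. The same Taylor expansion applies to derivatives. Now vary $\cE$, using $\delta(ds)=-\kappa\cdot\gamma\,ds$. The terms containing $\log\rho$ cancel, and the remaining terms are $\langle M,\tilde P\rangle$.
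\end{proof}

Let $S=(t,0)$ be the variation that scales both necks. Since
\begin{equation}\label{scale}
\cE(K,at)=a^2\Big(\cE(K,t)+\log a\int t^2ds\Big),
\end{equation}
at a critical point $\cE''(S,\cdot)$ is the differential of $\int t^2ds$.

\section{A Balanced Hopf Link}\label{link}

\begin{proposition}\label{prop:link}
If $\delta$ is small and $k$ is large, $\cE$ has a tame critical point $P_0$ with the following properties.
\begin{enumerate}
\item $K_1\cup K_2$ is a Hopf link, $\kappa=O(1)$, and $t=\tau(1+o(1))$.
\item $\psi_i/\tau=k\Phi+\log\min\{k\operatorname{dist}(\cdot,K_i),1\}(1+o(1))+o(k)$. Here $\Phi>0$ is a fixed continuous function, and $k\Phi=2\Lambda+o(k)$ on the curves.
\item If $\langle\xi,Y\rangle=0$, the equation $DM^\rho\tilde P=\xi$ has a solution with $\|\tilde P\|_j\lesssim\tau^{-1}\|\xi\|_{C^{j+2}}$ for each $j$. It is unique up to multiples of $Y$.
\item If also $\xi=O(\tau)$, then $\tilde P=\big(\int\xi_0t\,ds/\int t^2ds\big)S+\tilde P'$ up to a multiple of $Y$, where the components $\delta t/\tau$ and $\gamma$ of $\tilde P'$ have mean square $o(1)$.
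\end{enumerate}
\end{proposition}

We use the coordinates $X=(\cos\alpha\,e^{i(\chi+\beta)},\sin\alpha\,e^{i\beta})$ and $x=\cos2\alpha$, so that the Hopf fibers are the $\beta$-circles. The curve $K_i$ will be a graph $(\alpha_i,\beta_i)(\chi)$. The functions $\alpha_i$ and $\ts_i=t_i/\tau$ are even and $2\pi$-periodic, while $\beta_i$ is odd and
\[
\beta_1(\chi+2\pi)=\beta_1(\chi)+\tfrac{2\pi}k,\qquad\beta_2(\chi+2\pi)=\beta_2(\chi)-\tfrac{2\pi}k .
\]
The speed of a graph is $\ell=(\alpha_\chi^2+\cos^2\alpha\,(1+\beta_\chi)^2+\sin^2\alpha\,\beta_\chi^2)^{1/2}$, and we put $\mu_i=\ts_i\ell_i$. Before proving the proposition, we study two limiting problems. One governs the common position of the curves, and the other their relative position.

\subsection{The averaged problem}

Let $\bar G$ be the average of $G$ over the Hopf action. For a single periodic graph carrying two densities $\mu_i=\ts_i\ell$, let $B(\mu,\tilde\mu)=\iint\bar G\mu\tilde\mu\,d\chi\,d\chi'$ and
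\[
\bar\cE=B(\mu_1,\mu_1)+B(\mu_2,\mu_2)-B(\mu_1,\mu_2)-\bar\lambda\int_0^{2\pi}\big((\ts_1^2+\ts_2^2)\ell-2\cos\alpha_*\big)d\chi .
\]
The multiplier $\bar\lambda$ is one of the variables. The $j$th Fourier coefficient $G_j(x,x')=\int\bar Ge^{ij(\chi-\chi')}d\chi'$ is the Green function of
\begin{equation}\label{leg}
\partial_x(1-x^2)\partial_x-\frac{j^2}{1-x^2}+\frac32 .
\end{equation}
Put $g(x)=G_0(x,x)$. The next lemma is proved in the appendix.

\begin{lemma}\label{mean}
There is $x_*=\cos2\alpha_*\in(0,\frac1{50})$ such that $G_0(\cdot,x_*)>0$ and
\[
\alpha=\alpha_*,\quad\beta=0,\quad\ts_i=1,\quad\bar\lambda=\lambda_*:=\tfrac12g(x_*)\cos\alpha_*
\]
is a critical point of $\bar\cE$. Measure $(\alpha,\beta)$ in $H^1$ and $\ts_i$ in $L^2$. Then the kernel of the Hessian is spanned by $Y$, and the Hessian is boundedly invertible on a complement.
\end{lemma}

\subsection{The two-body problem}

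For $\zeta=\zeta_1+i\zeta_2\in\mathbb C\setminus i\pi\ZZ$, consider
\begin{equation}\label{ode}
\zeta''=-\nabla U(\zeta),\qquad U=\log|2\sinh\zeta| ,
\end{equation}
with time $\theta$ and energy $E=\frac12|\zeta'|^2+U$. For large $E$, each of the lines $\zeta_2=\pm\pi/2$ carries a periodic orbit. Its period $\Pi(E)$ tends to infinity with $E$.

\begin{lemma}\label{homoclinic}
For large $E$ these two orbits are hyperbolic in their energy level, and their unstable and stable manifolds meet transversally along a solution with $\zeta(-\theta)=\overline{\zeta(\theta)}$, $\zeta_1(0)>0$, and $0<\zeta_2<\pi$ for $\theta>0$.
\end{lemma}

\begin{proof}
Let $v=\sqrt{2E}$. We follow an orbit from one zero of $\zeta_1'$ to the next, and we identify the two sections by $\zeta_1\mapsto-\zeta_1$. As coordinates we use $a=\zeta_2-\pi/2$ and $b=v\zeta_2'$. We have
\[
U=|\zeta_1|-\sum_{n\ge1}\frac{e^{-2n|\zeta_1|}\cos2n\zeta_2}n,\qquad\int_\RR\partial_2U\,d\zeta_1=\pi-2\zeta_2\quad(0<\zeta_2<\pi).
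\]
The orbit takes time $v(1+o(1))$ to reach $\zeta_1=0$, crosses with speed $v(1+o(1))$, and takes time $v(1+o(1))$ to stop again. Use $\zeta_1$ as the independent variable where $|\zeta_1|\le E/2$. Elsewhere $\partial_2U$ is exponentially small. As $E\to\infty$ the return map converges, in $C^1$ on compact subsets of $\{|a+b|<\pi/2\}$, to the composition of $a\mapsto a+b$, $b\mapsto b+2a$, and $a\mapsto a+b$. This is
\[
(a,b)\mapsto(3a+4b,\,2a+3b).
\]
Its eigenvalues are $3\pm2\sqrt2$, and its stable line is $b=-a/\sqrt2$. The segment $-\pi/2\le a\le0$ of this line lies in the region of convergence. So for large $E$ the stable manifold crosses $\zeta_2=0$, with slope close to $-1/\sqrt2$. The symmetry $\zeta(\theta)\mapsto\overline{\zeta(-\theta)}$ takes it to the unstable manifold of the other orbit, which passes through the same point with the opposite slope.
\end{proof}

Fix a large $E_0$ with $\Pi'(E_0)\ne0$, and put
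\[
\eps^2=\frac{g(x_*)\sin^2\alpha_*}{k\cos\alpha_*},\qquad T=\frac{2\pi}\eps .
\]
Since $\Pi'\ne0$, there is $E=E_0+O(\eps)$ for which the solution in Lemma~\ref{homoclinic} is asymptotic to a periodic solution with $\zeta_1(T/4)=0$. Join the two by a cutoff near $\theta=T/8$. Extend the resulting path $\zeta^0$ from $[0,T/4]$ to $\RR$ by
\[
\zeta^0(T/2-\theta)=i\pi-\zeta^0(\theta),\qquad\zeta^0(-\theta)=\overline{\zeta^0(\theta)} .
\]
Then $\zeta^0(\theta+T)=\zeta^0(\theta)+2\pi i$, and $\zeta^0$ solves~\eqref{ode} up to an error exponentially small in $T$.

The inverse of the linearization of~\eqref{ode} grows with $T$, because the phase can drift. We remove this effect by letting the time vary. For $T$-periodic $p$ and $\zeta-\zeta^0$ with $\int p\,d\theta=0$, put
\[
\cA_0=\int_0^T\Big(\frac{|\zeta_\theta|^2}{2(1+p)}-(1+p)U(\zeta)\Big)d\theta,\qquad\mathfrak g=p_\theta-(\zeta-\zeta^0)\cdot\zeta^0_\theta .
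\]
The functional $\cA_0$ is invariant under the reparametrizations $\delta p=((1+p)\varphi)_\theta$, $\delta\zeta=\varphi\zeta_\theta$. At $(0,\zeta^0)$ these give
\begin{equation}\label{gauge}
\delta\mathfrak g=\varphi_{\theta\theta}-|\zeta^0_\theta|^2\varphi ,
\end{equation}
and this operator is invertible uniformly in $T$.

\begin{lemma}\label{uniform}
The Hessian of $\cA_0+\frac12\int\mathfrak g^2$ at $(0,\zeta^0)$ is invertible from $H^1$ to $H^{-1}$, uniformly in $k$.
\end{lemma}

\begin{proof}
First drop the constraint $\int p=0$. The Hessian is then an elliptic system with bounded coefficients. Suppose it is not uniformly invertible. Localizing with weights $e^{-\iota|\theta-\theta_k|}$, with $\iota>0$ small, we obtain a nonzero solution $(p,w)=O(e^{\iota|\theta|})$ of the limit system on $\RR$. The limit of $\zeta^0$ is a periodic or connecting orbit $\zeta$ of energy $E_0$.

Testing with reparametrizations shows that the linearization of $\mathfrak g$ lies in the kernel of~\eqref{gauge}, so it vanishes. If $\varphi'=p$, the remaining equations say that $w-\varphi\zeta'$ solves the linearization of~\eqref{ode} and does not change the energy. By Lemma~\ref{homoclinic} it is a multiple of $\zeta'$, and we may take $w=\varphi\zeta'$. Then $\varphi$ is in the kernel of~\eqref{gauge}, so $(p,w)=0$. This is a contradiction.

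The same weights show that the inverse has an exponentially decaying kernel. Consider the solution with right side $1$ in the equation for $p$ and $0$ in the equation for $w$. It is bounded, and away from $\theta\in\frac T2\ZZ$ it is close to the corresponding solution on the periodic orbit. That solution comes from varying $E$, so its $p$ has mean $\pm\Pi'/\Pi\ne0$. Hence $|\int p|\ge cT$, and restoring the constraint preserves uniform invertibility.
\end{proof}

\subsection{Expansion of the energy}

We look for a configuration of the form
\begin{gather*}
(\alpha_i,\beta_i)=(\alpha_*,0)+\eps c\pm k^{-1}(\zeta_1\sin\alpha_*,\zeta_2),\qquad\ts_i=1+\eps q_i,\\
\Lambda=k(\lambda_*+\eps\lambda),\qquad d\chi=\eps(1+p)\,d\theta,
\end{gather*}
with the upper sign for $i=1$. By~\eqref{scale}, a critical point of
\[
\cA=\eps^{-1}\Big[k^{-1}\cE(K,\ts)-\Lambda\int_0^{2\pi}(\ts_1^2\ell_1+\ts_2^2\ell_2-2\cos\alpha_*)\,d\chi\Big]
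\]
gives a critical point of $\cE$ with $\tau=e^{-\Lambda}$. The \emph{base point} is $\zeta=\zeta^0$, $p=c=q=\lambda=0$. We let the variables $\mathbf u=(p,\zeta,\zeta_\theta,c,c_\chi,q,\lambda)$ range over a small fixed complex neighborhood of the base point in the supremum norm.

We say that a functional has \emph{size} $a$ if it is a finite sum of terms $\iint\mathcal K\,d\theta'd\theta$ with $\int\sup|\mathcal K|\,d\theta'=O(a)$, and of single integrals with integrand $O(a)$. The integrands may depend on $\theta-\theta'$. They depend holomorphically on $\mathbf u(\theta)$, on $\mathbf u(\theta')$, and on averages over $[\theta',\theta]$ of holomorphic functions of $\mathbf u$. By Cauchy's estimates and Schur's test, the gradient of such a functional is $O(a)$ pointwise, and its Hessian is $O(a)$ on $L^2(d\theta)$. The corresponding bounds hold after differentiating in $\theta$, since the derivatives fall on $\mathbf u$.

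\begin{lemma}\label{expand}
Up to a constant,
\[
\cA=\cos\alpha_*\,\cA_0(p,\zeta)+\mathcal Q+\mathcal S+\mathcal N .
\]
Here $\mathcal Q$ is $\frac12k\eps$ times the Hessian of $\bar\cE$, evaluated on $(c,q,\lambda)$ as functions of $\chi$. The terms $\mathcal Q$, $\mathcal S$, $\mathcal N$ have sizes $1$, $\delta$, $\eps^{9/10}$. At the base point, the gradient of $\mathcal S$ and its $\theta$-derivatives are $O(\eps^{9/10})$.
\end{lemma}

\begin{proof}
Let $X_i(\chi)$ be the two curves and $X_c(\chi)$ the graph of $(\alpha_*,0)+\eps c$. The quantities $\alpha_i-\alpha_*$, $\partial_\chi(\alpha_i,\beta_i)$, and $\ts_i-1$ are $O(\eps)$, while $X_i-X_c=O(1/k)=O(\eps^2)$. The double integrals in $\cE/k$ are
\[
I_{il}=\iint\Gamma(X_i(\chi),X_l(\chi'))\,\mu_i(\chi)\mu_l(\chi')\,d\chi'd\chi,
\]
where $\Gamma$ is the sum of $G$, or of $G_\rho$, over the $k$th roots of unity. We put $d=\chi-\chi'\in[-\pi,\pi]$.

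\emph{The diagonal.} Remove the kernel $-\frac12e^{-(kd)^2}(D^2+\rho^2)^{-1/2}$ from $I_{ii}$, and combine it with the local term $-\int\ts_i^2\ell_i\log(k\rho)\,d\chi$. The quotient $D/|d|$ is a holomorphic function of the allowed kind. Expand the combination in the $O(\eps)$ quantities above. Its constant and linear parts are invariant under translation of $\chi$, so they can be computed with $\alpha_i$, $\partial_\chi\beta_i$, and $\ts_i$ constant. In that case $\log\rho$ cancels, and we get a constant and a term of size $\eps$.

The remainder is $\mathcal S$, and it has size $\eps^2\log(1/\rho)=O(\delta)$. At the base point, $\mathbf u$ changes by $O(|d|/\eps)$ between $\chi'$ and $\chi$. Freezing $\mathbf u$ in the gradient therefore costs $O(\eps)$, and then $\log\rho$ cancels again.

\emph{The rest of the kernel.} We claim that the remaining kernel equals
\begin{equation}\label{kernel}
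k\bar G(X_c(\chi),X_c(\chi'))+\mathcal D_{il}(d,\zeta(\chi))+a(d)\big(\pm\zeta_1(\chi)\pm\zeta_1(\chi')\big)
\end{equation}
up to an error whose bound has integral $O(\eps\log^Ck)$ in $d$. The signs are those of $i$ and $l$, and $a$ is even and $O(1+|\log|d||)$. The kernel $\mathcal D_{il}$ is the flat model for the difference between the remaining kernel and the first term. In this model the curves are rows of parallel lines, with spacing $2\pi\sin\alpha_*/k$ and with the displacement given by $\zeta(\chi)$.

For $|d|\ge k^{-1}\log^2k$, the function $G$ is analytic in the Hopf angle on a strip of width comparable to $|d|$. Hence $\Gamma=k\bar G+O(ke^{-ck|d|})$. Now $\bar G$ is a Green function on the quotient $2$-sphere. Near the diagonal it has the form $b_1\log(d^2+b_2(\alpha-\alpha')^2)+b_3$ with analytic $b_j$. Write $\alpha_i(\chi)-\alpha_l(\chi')=d_c+e$, where $d_c=O(\eps d)$ comes from $X_c$ and $e=O(1/k)$. The cross term $d_ce$ contributes $O(\eps/|d|)$. Replacing $\zeta(\chi')$ by $\zeta(\chi)$ in $e^2$ costs $O(1/(k\eps|d|))=O(\eps/|d|)$. The variation of the $b_j$ gives the last term of~\eqref{kernel}, up to errors of the stated size.

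For $|d|\le k^{-1}\log^2k$, compare the sum with the integral over Hopf angles larger than $k^{-1}\log^4k$, using a smooth cutoff. They differ by $O(\log k)$ more than in the flat model. For smaller angles, the flat model is accurate to a relative error $O(\eps\log^Ck)$. This proves the claim.

The last term of~\eqref{kernel} cancels in $I_{11}+I_{22}-I_{12}$, up to size $\eps$. The integral of $\mathcal D_{ii}$ is a constant. The potential of a row of lines is $U(\zeta)$ plus a constant, and the average of $U$ over $\zeta_2$ vanishes at $\zeta_1=0$. So the contribution of $\mathcal D_{12}$ to $-I_{12}$ is $-\cos\alpha_*\int U(\zeta)\,d\chi$.

\emph{The averaged terms.} The local term $\int\ts_i^2\ell_i(\log(k\ts_i/2)-\frac12)$ is a constant up to size $\eps\log k$. What remains is $k\bar\cE$ on the graph $X_c$, with $\ell$ replaced by $\ell_i$. Expand it to second order, with an error of size $k\eps^3=O(\eps)$. We have
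\[
\ell_i=\ell_c\pm\big(k^{-1}\cos\alpha_*\,\partial_\chi\zeta_2+O(\eps^2)\big)+\frac{\sin^2\alpha_*\,|\zeta_\chi|^2}{2k^2\cos\alpha_*}+O(\eps^3).
\]
With $\ell_i=\ell_c$ we get a constant and $\mathcal Q$, by Lemma~\ref{mean}. The terms of $B$ that are linear in $\mu_i-\cos\alpha_*$ combine with the $\lambda_*$ term to give $k\lambda_*\sum_i\int(1-\eps^2q_i^2)\ell_i$. Here the $\pm$ terms cancel, and the term in $|\zeta_\chi|^2$ gives the kinetic part of $\cos\alpha_*\cA_0$, by the choice of $\eps$.

The other new terms either cancel between $i=1$ and $i=2$, or have the form $B(\partial_\chi\zeta_2,O(\eps))$. Integrate these by parts. The resulting kernel is bounded by $C\eps|\zeta_2(\chi)-\zeta_2(\chi')|/|d|$, so they have size $\eps\log k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
Add to $\cA$ the two terms
\[
\tfrac12\cos\alpha_*\int\mathfrak g^2d\theta+\frac1{2\eps}\Big(\int c^\alpha\cos\chi\,d\chi\Big)^2,
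\]
where $c^\alpha$ is the first component of $c$. Note that $Y$ moves $\alpha$ by a nonzero multiple of $\cos\chi$. We measure a variation by the $L^2(d\theta)$ norm of the variations of $\mathbf u$ and $p_\theta$. By Lemmas~\ref{mean}, \ref{uniform}, and~\ref{expand}, the Hessian at the base point is uniformly invertible if $\delta$ is small. This remains true with one more $\theta$-derivative, and that norm controls $\sup|\mathbf u|$.

The gradient at the base point has norm $O(\eps^{9/10}T^{1/2})=O(\eps^{2/5})$. The inverse function theorem gives a critical point at distance $O(\eps^{2/5})$. Differentiating the equation in $\theta$, and inverting the same Hessian each time, gives the same bound for every $\theta$-derivative. Since $\cA$ is invariant under reparametrization and~\eqref{gauge} is invertible, $\mathfrak g=0$. Since $\cA$ is invariant under $Y$, the second added term also vanishes. We obtain a tame critical point of $\cE$, with $\kappa=O(1)$ and $\ts_i=1+o(1)$. Comparing the sum $\Gamma$ with its integral, as above, gives (2) with $\Phi=\cos\alpha_*\,G_0(x,x_*)$.

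The added terms drop out of the linearized problem in the same way. So $\cE''$ is invertible modulo $Y$ on the variations that preserve $\int t^2ds$. By~\eqref{scale}, these form the $\cE''$-orthogonal complement of $S$. This gives (3), and the coefficient of $S$ in (4).

Consider a variation of $\mathbf u$ of mean square $1$. It changes $\chi(\theta)$ by $O(1)$. The $\chi$-derivatives of $\alpha_i,\beta_i,\ts_i$ are $O(\eps^{2/5})$, so it changes these functions of $\chi$ by $O(\eps^{2/5})$ in root mean square. If $\xi=O(\tau)$, the right side of the linearized problem is therefore $O(\eps^{2/5})$ in root mean square, and $\tilde P'$ is $O(\eps^{4/5})$. This proves (4).

It remains to identify the link. As $\chi$ goes from $0$ to $\pi$, the path $\zeta^0$ crosses the strip $0<\zeta_2<\pi$, from a point with $\zeta_1>0$ to a point with $\zeta_1<0$. So our link is isotopic, through disjoint graphs, to the one given by $\beta_i=\pm\chi/k$ and $\cos\alpha_i=a\mp b\cos\chi$, where $a=\cos\alpha_*$ and $b>0$ is small. Each of these curves meets each disk $\{\beta=\text{const}\}$ once, so they form a closed braid with two strands. The difference of their first coordinates is
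\[
e^{i\beta}\big(2ia\sin k\beta-2b\cos^2k\beta\big).
\]
The second factor is nonzero and has non-positive real part. The strands therefore make exactly one full turn about each other, and the link is a Hopf link.
\end{proof}

\section{Connecting the Sheets}\label{connect}

We fix a large number $N$, to be specified in Section~\ref{proof}, and call a quantity \emph{negligible} if it is $O(\tau^N)$. The expansions below can be truncated at any order, so a fixed loss of powers of $\tau$ does not matter.

To deal with $Y$, let $f_0$ be $Y\psi_2/(k\tau)$, computed at $P_0$, multiplied by a fixed non-negative cutoff supported in $\{|x|>\frac12\}$. Since $\Phi$ is not constant there, $\int f_0\,Y\psi_2\gtrsim\tau$. For $|b|\le1$ we add $b\tau L^{-1}f_0$ to $u_3$, so that $M$ and $M^\rho$ become functions of $(P,b)$. We regard $f_0$ as a function on the third sheet. Put $R=\tau^{1/2}$.

\begin{proposition}\label{formal}
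For tame $(P,b)$ there are three graphs, defined for $r\ge R$, two necks, defined for $r\le2R$, and a pair $\cM=M+O^*(\tau^2)$, with the following properties.
\begin{enumerate}
\item The graphs are given by $u_j+O^*(\tau^2/r)$, and $H-b\tau f_0$ is negligible on them.
\item The necks are normal graphs over the catenoid of finite sums $V_1+V_2+\cdots$ with $V_j=O^*(r^j)$, and $H$ is negligible on them. The term $V_1$ is $t(\kappa\cdot e^{i\phi})F$ plus a tilt of the catenoid.
\item On $R\le r\le2R$, the graphs differ from the upper and lower ends of the necks by $\pm(\cM_0+\cM_1\cdot y)+O^*(\tau\|\cM\|_{C^j})$ and a negligible term, for some $j$.
\end{enumerate}
On each graph, $r$ is the distance to the curves at which that graph has a neck. The estimates persist under $\partial_s$ and $r\nabla$, and under differentiation in $(P,b)$, with a loss of finitely many derivatives.
\end{proposition}

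\begin{proof}
We expand both equations in powers of $\tau$, treating $t/\tau$ and $\log t$ as coefficients.

The outer term of order $j$ solves $Lu=f$. The function $f$ is determined by the earlier terms, and near the curves it has an expansion in $r^a(\log r)^{a'}e^{il\phi}$. The solution has an expansion of the same kind. It is uniquely determined once we prescribe the coefficients of $\log r$ and of $r^{-l}e^{\pm il\phi}$, $l\ge1$. Indeed, we can solve for the singular terms recursively using $\Delta_y$, cut them off, and apply $L^{-1}$ to the remainder.

The inner term $V_j$ solves $J_0V_j=f$ for each $s$. Again $f$ is determined by the earlier terms, because $t\partial_s$ has order $\tau$. It has finitely many angular modes, so we solve by variation of parameters. In each mode and parity, one Jacobi field is free. By the list in Section~\ref{match}, we can use it to prescribe the coefficient of $r^le^{\pm il\phi}$ in the ends, with two exceptions. These are the even parts of the modes $0$ and $1$. In the first we require that there be no term $\log(r/t)$, and in the second that $V_j$ vanish at $z=0$.

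We now let each series prescribe the free coefficients of the other. The coefficient of $r^l$ at inner order $j$ is read from outer order $j+1-l$. The coefficient of $r^{-l}$ at outer order $j$ is read from inner order $j-1-l$, where $l=0$ stands for $\log r$. This is circular only for $l=0$. But adding $\tanh z$ to $V_j$ does not change its logarithmic terms. So we may find $V_j$ up to $\tanh z$, then the outer term of order $j+1$, and then the multiple of $\tanh z$. By induction, the outer term of order $j$ is $O^*(\tau^jr^{1-j})$ and $V_j=O^*(r^j)$. Since $R=\tau/R=\tau^{1/2}$, truncation at high order gives (1) and (2).

Near $K_i$, both series are formal solutions of the equation for a graph. Such a solution is determined by its coefficients of $\log r$ and $r^{\pm l}e^{\pm il\phi}$. These agree, apart from the two exceptions, and we define $\cM$ as the total difference in those two. The difference of the two solutions satisfies a linear equation with operator $L+O^*(\tau^2r^{-2})\nabla^2+O^*(\tau^2r^{-3})\nabla+O^*(\tau)$. It is therefore $\pm(\cM_0+\cM_1\cdot y)$ plus $O^*(r^2+\tau^2/r)$ times derivatives of $\cM$. This gives (3). Every step is a linear operation depending smoothly on $(P,b)$, with polynomial bounds, and the last statement follows.
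\end{proof}

Let $\Sigma(P,b)$ be the hypersurface obtained by joining the graphs to the necks with a cutoff function of $r/R$.

\begin{lemma}\label{approx}
There is a tame $(P,b)$, within $O^*(\rho)$ of $(P_0,0)$, such that $\cM$, $b$, and the function $H$ of $\Sigma=\Sigma(P,b)$ are negligible. For any smooth $\xi$ there is $(\tilde P,\tilde b)$ with
\begin{equation}\label{rightinv}
D\cM(\tilde P,\tilde b)=\xi+O(\tau^N\|\xi\|_{C^{j'}}),\qquad\|\tilde P\|_j+|\tilde b|\lesssim\tau^{-1}\|\xi\|_{C^{j'}},
\end{equation}
where $j'$ depends on $j$ and $N$.
\end{lemma}

\begin{proof}
The derivative $\partial_bM$ consists of the value and normal gradient of $\frac\tau2L^{-1}f_0$ on $K_2$. By Green's formula,
\[
|\langle\partial_bM,Y\rangle|=\frac\tau{2\pi}\int f_0\,Y\psi_2\gtrsim\tau^2 .
\]
So Proposition~\ref{prop:link}(3) provides a right inverse for $DM^\rho$ in the variables $(P,b)$. By Claim~\ref{var} and Proposition~\ref{formal}, it is a right inverse for $D\cM$ up to a relative error $O^*(\rho)$, at all points within $O^*(\rho)$ of $(P_0,0)$. (We take $\delta$ small enough that $\tau\le\rho$.) Each step of Newton's iteration with this fixed operator gains a factor $O^*(\rho)$ and loses finitely many derivatives. Since $\rho$ is at most a fixed positive power of $\tau$, a bounded number of steps makes $\cM$ negligible. The same iteration gives~\eqref{rightinv}. Finally, $\cF$ is invariant under $Y$, so $H$ is orthogonal to $Y\cdot\nu$. It follows that $b$ is negligible.
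\end{proof}

\begin{claim}\label{sphere}
$\Sigma$ is embedded and diffeomorphic to $S^3$.
\end{claim}

\begin{proof}
By Proposition~\ref{prop:link}(2), both $u_2-u_1=2\psi_1-\psi_2$ and $u_3-u_2=2\psi_2-\psi_1$ are at least $ck\tau$ wherever the corresponding graphs are defined. On a neck, $|h-m|\le(\frac12+o(1))\tau\Lambda$, while the remaining sheet passes at distance $(3+o(1))\tau\Lambda$ from $m$. So $\Sigma$ is embedded.

It is the union of the exteriors of $K_1$, of $K_1\cup K_2$, and of $K_2$, glued by the identity along their boundary tori. The exterior of the Hopf link is $T^2\times[0,1]$, and in it a longitude of $K_1$ is isotopic to a meridian of $K_2$. The first two pieces therefore form a solid torus in which the meridian of $K_2$ bounds a disk. Attaching this to the exterior of $K_2$ gives $S^3$.
\end{proof}

\section{The Jacobi Operator}\label{jacobi}

On a neck, put $\sigma=\int ds/t$, measured from $\chi=0$. Fix a small $\delta'>0$, and let $R_0=\tau^{\delta'}$. We identify the part $r\le8R_0$ of the neck and its two sheets with a portion of the product of the catenoid and the $\sigma$-axis. By Proposition~\ref{formal},
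\begin{equation}\label{error}
\big|Jv-t^{-2}(J_0+\partial_\sigma^2)v\big|\lesssim r|\nabla^2v|+|\nabla v|+|v|/r .
\end{equation}
For translations we need a better estimate. In the coordinates $(s,y,h)$, a translation in $y$ changes only the smooth coefficients in the formula for $H$. Its effect is bounded by $r|A|$, $|A(\partial_s,\cdot)|$, $|h|$, and the horizontal part of $\nu$, and each of these is $O^*(\tau/r)$. So, for a normal field $\gamma(s)$,
\begin{equation}\label{transl}
J(\gamma\cdot\nu)=\gamma''\cdot\nu+O^*(\tau/r)(|\gamma|+|\gamma'|)+O^*(\tau)|\gamma''| .
\end{equation}
A translation in $h$ changes only the weight, and so $J(a(s)\nu_h)=O^*(\|a\|_{C^2})$.

The invariant functions of $\sigma$ on $K_i$ are spanned by cosines whose frequencies have spacing $\gtrsim\tau$. Let $\omega_i$ be a frequency closest to $\omega$.

\begin{lemma}\label{modes}
Let $v=t^{-1/2}a(\sigma)\Psi$ on a neck. The $\Psi$-component of $t^{5/2}Jv$ is $a''+\omega^2a$, up to an operator of norm $O^*(\tau^2)$ from $H^2(d\sigma)$ to $L^2(d\sigma)$. Moreover, there are numbers $\lambda_i$ and functions
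\[
e_i=\tau^{3/2}t^{-1/2}\Psi\cos\omega_i\sigma+O^*(\tau^2)
\]
such that $Je_i-\lambda_it^{-2}e_i$ is negligible. Each $e_i$ is the real part of $e^{i\omega_i\sigma}$ times a function that is tame in $s$ and decays exponentially in $r/t$.
\end{lemma}

\begin{proof}
To leading order, the bilinear form of $-J$ on two such functions is a constant multiple of $\int(a'\tilde a'-\omega^2a\tilde a)\,d\sigma$. The terms of order $\tau$ are linear in $t\kappa$, the tilt, $m_s$, and $t_s$. The first three contribute nothing, by symmetry in $\phi$ or in $z$. The form is symmetric and is unchanged when $s$ is reversed. So the last contribution is a multiple of $\int t_s(a\tilde a)'\,d\sigma$, which has order $\tau^2$ after an integration by parts.

We find the amplitude of $e^{i\omega_i\sigma}$ in $e_i$ as a power series in $\tau$, starting with $\lambda_i=\omega^2-\omega_i^2$. At each order we invert $J_0-\omega^2$ on the complement of $\Psi$. The $\Psi$-component of the equation prescribes the $s$-derivative of the preceding coefficient of $t^{-1/2}\Psi$. We choose the next term of $\lambda_i$ so that this coefficient is periodic. That term is real, by the reflection symmetry.
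\end{proof}

\begin{proposition}\label{linear}
There is $C_0$, independent of $N$, such that every $f\in L^2(\Sigma)$ can be written as
\[
f=Jv+c_0f_0+c_1t^{-2}e_1+c_2t^{-2}e_2,\qquad\|v\|+\sum|c_j|\le\tau^{-C_0}\|f\| .
\]
\end{proposition}

\begin{proof}
All norms are $L^2$ norms. By iteration, it is enough to solve up to a remainder $O^*(R_0)\|f\|$. We treat three kinds of $f$, and we ignore the exponentially small errors caused by cutting off $\Psi$.

\emph{Case 1: $f$ vanishes on the parts $r\le R_0$ of both necks.} Solve $Lw_j=f$ on each sheet. The two functions $w_j$ that belong to the neck along $K_i$ satisfy $Lw_j=0$ for $r<R_0$. If $\delta'$ is small, all the derivatives of $w_j$ that we need are therefore bounded near $K_i$ by $A=\tau^{-1/8}\|f\|$. Split the values and normal gradients of this pair on $K_i$ into a mean and a half-difference $\xi$.

Continue the mean across the neck using the Jacobi fields $\nu_h$ and $t(\sinh z+z\sech z)e^{\pm i\phi}$. Choose $(\tilde P,\tilde b)$ by~\eqref{rightinv} for $-\xi$, and add the corresponding derivatives of the graphs and of the necks. By Proposition~\ref{formal}(3), the inner and outer functions now agree on $R\le r\le2R$ up to $O^*(\tau A)$. Joining them costs $O^*(\tau A/R)$ in $L^2$. The inner error is $O^*(A)$ pointwise, and so it is $O^*(RA)$ in $L^2$. The difference $J-L$ on the graphs contributes $O^*(\tau^2R^{-3}A)$. Modulo $f_0$, the remainder is $O^*(\tau^{3/8})\|f\|$.

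\emph{Case 2: $f$ is supported in $r\le2R_0$ on a neck, and is orthogonal to $\Psi$ for each $s$.} We solve $t^{-2}(J_0+\partial_\sigma^2)v=f$ among functions orthogonal to $\Psi$, with $v=0$ at $r/t=6R_0/\tau$. To estimate $v$, consider the form
\[
Q(v)=\int\big(v_z^2+(l^2-2\sech^2z)v^2\big)dz
\]
in each mode. The interval of integration has length $\lesssim1$. For $l\ge2$ the form is coercive. For $l=0$ and $v$ odd, it equals $\int\tanh^2z\,((v/\tanh z)_z)^2$. For $l=0$ and $v$ even, choose $a$ with $\int(v-a\Psi)\sech^2z=0$. The spectrum of the round $2$-sphere gives $Q(v-a\Psi)\ge\frac23\int(v-a\Psi)_z^2$, and $Q(v)=Q(v-a\Psi)+a^2|Q(\Psi)|$. In all these cases $\int(v_z^2+v^2)\lesssim Q(v)$.

For $l=1$, write $v=a(z)\sech z$, so that $Q(v)=\int a_z^2\sech^2z$. Let $\bar a$ be the average of $a$ over $|z|\le1$. Then the previous estimate holds for $v-\bar a\sech z$, and the boundary condition gives $|\bar a|^2\lesssim(R_0/\tau)^2Q(v)$.

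Thus $v=\gamma(s)\cdot\nu^0+v_1$, where $\nu^0$ is the normal of the catenoid. The energy estimate and local elliptic estimates give
\begin{gather*}
\|r\nabla^2v_1\|+\|\nabla v_1\|+\|v_1/r\|\lesssim R_0\|f\|,\\
\tau\big(R_0^{-2}\|\gamma\|+R_0^{-1}\|\gamma'\|+\|\gamma''\|\big)\lesssim\|f\| .
\end{gather*}
On $\Sigma$ we use the function $\gamma\cdot\nu+v_1$, cut off between $r=3R_0$ and $r=4R_0$. We have $\gamma''\cdot(\nu-\nu^0)=O^*(\tau)|\gamma''|$. By~\eqref{error} and~\eqref{transl}, the remainder is $O^*(R_0)\|f\|$, apart from the terms produced by the cutoff. Those are $O^*(\|f\|)$, and Case 1 removes them.

\emph{Case 3: $f=t^{-5/2}f_1(\sigma)\Psi$ on the neck along $K_i$.} After subtracting a multiple of $t^{-2}e_i$, we may assume that $f_1$ is orthogonal to $\cos\omega_i\sigma$. Then $a''+\omega^2a=f_1$ has a solution with $\|a\|_{H^2}\lesssim\tau^{-1}\|f_1\|$. The function $t^{-1/2}a\Psi$ leaves a remainder $O^*(\|f\|)$, by~\eqref{error}. Its $\Psi$-component is $O^*(\tau)\|f\|$, by Lemma~\ref{modes}, and Case 2 removes the rest.
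\end{proof}

\section{An Embedded $S^3$ Self-Shrinker}\label{proof}

Fix $n_0$ much larger than $C_0$ and the other absolute exponents that appear below, and take $N=10^5n_0$. For at least one $n\in\{n_0,30n_0,900n_0\}$, neither $|\lambda_1|$ nor $|\lambda_2|$ lies in $(\tau^{30n},\tau^n]$. We call $i$ \emph{resonant} if $|\lambda_i|\le\tau^{30n}$. Let $\mathcal V$ be the span of $e_0=Y\cdot\nu$ and the resonant $e_i$. These functions are almost orthogonal, and $J=O(\tau^{29n})$ on $\mathcal V$.

If $i$ is not resonant, $t^{-2}e_i$ is $J(e_i/\lambda_i)$ up to $O(\tau^{N-n})$. Proposition~\ref{linear} then inverts $J$ modulo a space of dimension $\dim\mathcal V$, with norm at most $\tau^{-3n/2}$. So $J$ has at most $\dim\mathcal V$ eigenvalues of modulus less than $\tau^{3n/2}$. It follows that the compression of $J$ to $\mathcal V^\perp$ is invertible. By elliptic estimates, its inverse has norm at most $\tau^{-2n}$ from $C^{0,1/2}$ to $C^{2,1/2}$.

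We regard $\cF$ as a function of normal graphs over $\Sigma$. Its first few derivatives are bounded by absolute powers of $\tau^{-1}$. For $e=\sum a_ie_i$, summed over the resonant $i$, with $|a|\le\tau^{10n}$, the contraction principle gives $w(a)\in\mathcal V^\perp$ such that the gradient of $\cF$ at $e+w(a)$ lies in $\mathcal V$. Put $W(a)=\cF(e+w(a))$.

The cubic term $\cF'''(e,e,e)$ is negligible, since its integrand is a sum of tame functions multiplied by odd powers of $e^{i\omega_i\sigma}$. Hence, for $|a|=\tau^{10n}$,
\begin{equation}\label{reduced}
\nabla W=\nabla W_4+O(\tau^{31n}),\qquad W_4=\tfrac1{24}\cF''''(e,e,e,e)-\tfrac12\big(\Theta,(-J)^{-1}\Theta\big).
\end{equation}
Here $\Theta=\frac12\cF'''(e,e,\cdot)$, and the inverse is taken on $\mathcal V^\perp$.

To evaluate $W_4$, consider the flat neck. Put $\varsigma=\sech^2z$. The normal graph of $v(z,\sigma)$ has area density
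\[
\varsigma^{-1}(1-\varsigma^2v^2)\sqrt{1+v_\sigma^2+\varsigma v_z^2(1+\varsigma v)^{-2}} .
\]
The cubic and quartic parts of this density are
\begin{equation}\label{density}
-\varsigma vv_z^2\qquad\text{and}\qquad\varsigma^2v^2v_z^2-\tfrac12\varsigma v^2v_\sigma^2-\frac{(v_\sigma^2+\varsigma v_z^2)^2}{8\varsigma}.
\end{equation}
Take $v=\Psi\cos\omega\sigma$. Let $I_4$ be the quartic part, averaged in $\sigma$ and integrated over $z>0$. The gradient of the cubic part is $\frac12\vartheta(1+\cos2\omega\sigma)$, where $\vartheta=2(\varsigma\Psi\Psi')'-\varsigma\Psi'^2$. Let $v_0$ be the bounded even solution of $-v_0''-2\varsigma v_0=\vartheta$. The following inequality is proved in the appendix.

\begin{lemma}\label{sign}
$c_*:=I_4-\frac18\int_0^\infty\vartheta v_0\,dz<0$.
\end{lemma}

\begin{proposition}\label{quartic}
$W_4(a)\le4\pi(c_*+o(1))\sum_ia_i^4\int_{K_i}t^2ds$.
\end{proposition}

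\begin{proof}
By homogeneity we may take $|a|=1$. Put $\Omega_i=4\pi\int_{K_i}t^2ds$, and set $a_i=0$ if $i$ is not resonant. The first term of $W_4$ is $\sum\Omega_ia_i^4(I_4+o(1))$. Differentiating the identity $d\cF(Y)=0$ twice shows that $(\Theta,e_0)=O(\tau^{28n})$. So we may compute the second term from any $w$, bounded by an absolute power of $\tau^{-1}$, that solves $-Jw=\Theta$ up to $O(\tau^{20n})$.

Split $\Theta$ into a part containing $e^{\pm2i\omega_i\sigma}$ and a tame part $\bar\Theta$. We solve for the first part by a power series, inverting the positive operator $4\omega_i^2-J_0$ at each order. Its contribution to $(\Theta,w)$ is non-negative to leading order. The cross terms between the two parts are negligible.

For $\bar\Theta$ we run the linearization of the construction in Proposition~\ref{formal}, with $\bar\Theta$ as an inner source. The leading inner term is $\frac12a_i^2tv_0(1+o(1))$. Put $b_0=v_0(\infty)$. Since $v_0$ has no logarithmic growth, the outer terms are of order $\tau^2$. The necks then exceed the graphs by a mismatch $\xi$ with
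\[
\xi_0=\tfrac12a_i^2b_0t+o(\tau),\qquad\xi_1=O(\tau).
\]
To see the second estimate, note that the inner terms of relative order $\tau$ are linear in $t\kappa$, the tilt, $m_s$, and $t_s$, with coefficients bounded independently of $k$. Only $t\kappa$ can contribute to the even part of the mode $1$, and $\kappa=O(1)$.

We cancel $\xi$ by adding the derivative of $\Sigma(P,b)$ in the direction given by~\eqref{rightinv}. Pairing the resulting equation with $e_0$ shows that $\tilde b=O(\tau^{27n})$. So we have found a suitable $w$, and $DM^\rho\tilde P=\xi+O^*(\rho\tau)$ at $P_0$. After removing a multiple of $Y$, Proposition~\ref{prop:link}(4) gives
\[
\tilde P=\tfrac12b_0\frac{\sum\Omega_ia_i^2}{\sum\Omega_i}\,S+o(1)\quad\text{in mean square.}
\]

Where $\bar\Theta$ is concentrated, the normal variation induced by $\tilde P$ is
\[
\gamma\cdot\nu+\delta t\,(z\tanh z-1)+\delta m\tanh z+O^*(\tau^2).
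\]
The pairing of $\bar\Theta$ with $\gamma\cdot\nu$ vanishes to leading order, by symmetry in $\phi$. By the argument used for $\xi_1$, the next term is $O(\int t^2|\kappa||\gamma|\,ds)=o(\Omega_i)$. The term in $\delta m$ drops out by parity. Green's formula gives $\int_0^\infty\vartheta\,(z\tanh z-1)\,dz=b_0$. Therefore
\[
(\bar\Theta,w)=\frac14\sum\Omega_ia_i^4\int_0^\infty\vartheta v_0\,dz+\frac{b_0^2}4\,\frac{(\sum\Omega_ia_i^2)^2}{\sum\Omega_i}+o(\Omega_1+\Omega_2).
\]
The middle term is non-negative, and $\Omega_1/\Omega_2\to1$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
By~\eqref{reduced}, Lemma~\ref{sign}, and Proposition~\ref{quartic}, we have $a\cdot\nabla W<0$ when $|a|=\tau^{10n}$. So $W$ has a maximum inside this ball. (If neither neck is resonant, the ball is a point.) At the corresponding graph, the gradient of $\cF$ lies in $\mathcal V$ and is orthogonal to the resonant $e_i$. It is also orthogonal to the variation induced by $Y$, which is close to $e_0$. Hence it vanishes. The gradient is itself an invariant function, so the graph is critical for all variations.

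We have found a smooth self-shrinker $\Sigma_k$. It is a normal graph over $\Sigma$ with $C^2$ norm at most $\tau^{9n}$. By Claim~\ref{sphere}, it is embedded and diffeomorphic to $S^3$. Outside a set whose area tends to zero, it consists of three graphs over the round sphere whose heights and slopes tend to zero. On the necks, $|A|$ reaches values comparable to $1/\tau$. This proves the remaining statements.
\end{proof}

\section{Appendix: Two Computations}

\subsection{Proof of Lemma~\ref{mean}}

Let $p_j$ be the solution of the homogeneous equation~\eqref{leg} that is regular at $x=-1$. Put $y_j=(1-x^2)p_j'/p_j$ and $g_j(x)=G_j(x,x)$. Then
\begin{gather}
(1-x^2)y_j'=j^2-\tfrac32(1-x^2)-y_j^2,\label{ric}\\
g_j=\frac{-1}{y_j(x)+y_j(-x)},\qquad(1-x^2)\frac{g_j'}{g_j}=y_j(x)-y_j(-x).\notag
\end{gather}
We have $p_0=1-\sum_{n\ge1}c_n(\frac{1+x}2)^n$, with $c_1=\frac32$ and $c_{n+1}=c_n\frac{n(n+1)-3/2}{(n+1)^2}$. The numbers $nc_n$ are positive and decreasing. Ten terms and a geometric bound for the tail give
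\[
0.18516<p_0(0)<0.18519,\qquad0.9077<-p_0'(0)<0.9080 .
\]
So $4.9<-y_0(0)<4.91$. By~\eqref{ric}, for $|x|\le\frac1{50}$ we have $4.2<-y_0<5.7$ and $y_0'<-19$.

The logarithmic derivative of $g\cos\alpha$, multiplied by $1-x^2$, is $y_0(x)-y_0(-x)+\frac12(1-x)$. Hence $g\cos\alpha$ has a nondegenerate local maximum at some $x_*\in(0,\frac1{50})$. Comparing with $x=0$ gives $\frac1{10}<g(x_*)<\frac1{9.8}$. Also $p_0>0$ on $[-1,\frac1{50}]$, so $G_0(\cdot,x_*)>0$. From now on, everything is evaluated at $x_*$.

Write $\mu_{1,2}=\mu\pm\tilde\mu$. For $\bar\lambda=\lambda_*$, and up to a constant,
\[
\bar\cE=B(\mu,\mu)-2\lambda_*\int\frac{\mu^2}\ell+3B(\tilde\mu,\tilde\mu)-2\lambda_*\int\frac{\tilde\mu^2}\ell .
\]
The stated point is critical, and the Hessian splits into Fourier modes. For $j\ge1$ the operator~\eqref{leg} is negative definite, since $\frac32<j(j+1)$, and so $g_j<0$. The coefficient of $\tilde\mu^2$ is $3g_j-g$, which is bounded away from zero for $j\ge0$. On constants, the first two terms are a multiple of $\mu^2(g(x)-2\lambda_*/\cos\alpha)$. The only null direction is $\mu$, and the multiplier pairs nontrivially with it. This settles $j=0$.

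For $j\ge1$, let $\delta x$, $\delta\mu/\mu$, and $\beta_\chi$ be $X$, $m$, and $m-q$ times $\cos j\chi$. Put $b=\frac1{2(1+x)}$ and $r=\frac{1-x}{2(1+x)}$, so that $g'=-bg$ and $0.48<r<0.5$. Expanding $B$ and $\ell$, we find that the second order term is a positive multiple of
\[
g_jm^2-gq^2+gr(m-q)^2+X(g_j'm+gbq)+A_jX^2,
\]
where
\[
A_j=\frac{xg'-\frac32g}{1-x^2}+\frac{|g_j|\,y_j(x)y_j(-x)}{(1-x^2)^2}-\frac32gb^2+\frac{gj^2}{4(1-x^2)(1+x)} .
\]
The first two terms are the regular parts of $\partial_x^2G_0$ and $\partial_x\partial_{x'}G_j$ on the diagonal. Their delta functions cancel, as one sees by mollifying $\bar G$.

Put $\gamma_j=-g_j/g$. After division by $g$, the block in $(m,q)$ has determinant $D_j=\gamma_j(1-r)-r$. The function $j-a(1-x^2)$ is a supersolution of~\eqref{ric} where $2ax+a^2(1-x^2)+\frac32\ge2ja$, and a subsolution where the reverse inequality holds. Since $y_j(-1)=j$, for $|x|\le\frac1{50}$ we get
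\[
y_j\le j-\frac{3(1-x^2)}{4(j+1)}\quad(j\ge1),\qquad y_j\ge j-\frac{0.9}j\quad(j\ge2).
\]
In particular $A_j/g\ge5+j^2/5$ for $j\ge2$.

For $1\le j\le5$ we have $\gamma_j>9.8/9.76>1$, so the block is negative definite. For $2\le j\le5$ the full form is then nondegenerate, because $A_j>0$. For $j=1$ its kernel has dimension at most one, and it contains $Y$.

For $j\ge6$ we have $\gamma_j<10/11.7<0.86$. So $D_j<-0.03$ and $|g_j'/g|<0.13$. Eliminating $(m,q)$ changes $A_j/g$ by at most
\[
\frac{0.52\cdot0.13^2+0.13\cdot0.5+0.5\cdot0.5^2}{4\cdot0.03}<2 .
\]
The form is therefore nondegenerate, uniformly in the variables $(m,q,jX)$. \qed

\subsection{Proof of Lemma~\ref{sign}}

Put $Z=\tanh z$ and $\lambda=\omega^2$, so that $\Psi''=(\lambda/\varsigma-2\varsigma)\Psi$. All integrals are over $z>0$. The test function $\varsigma$ gives $\lambda\ge\frac8{15}$, and clearly $\lambda<2$. Since $\Psi''$ changes sign once, $y=-\Psi'/\Psi$ is non-negative. It satisfies $y'=y^2+2\varsigma-\lambda/\varsigma$.

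Let $E=\lambda\Psi^2-\varsigma\Psi'^2$ and $F_0=\frac12E-2\varsigma Z\Psi\Psi'$. Differentiation gives
\[
E'=2\varsigma Z\Psi'^2+4\varsigma^2\Psi\Psi',\qquad F_0'=-\vartheta Z .
\]
It follows that $(v_0/Z)'=F_0/Z^2$ and $v_0(0)=-F_0(0)$. Integrate $\vartheta v_0=-F_0'v_0/Z$ by parts. Then integrate the term $E^2/4Z^2$ by parts, using $Z^{-2}=1-(Z^{-1})'$. The two boundary terms at $0$ cancel, and
\[
\int\vartheta v_0=\int\Big(\tfrac14E^2+E(\varsigma\Psi'^2-2\varsigma Z\Psi\Psi')+4\varsigma^2\Psi^2\Psi'^2\Big).
\]
By~\eqref{density},
\[
-8I_4=\int\Psi^4\Big(-3\varsigma^2y^2+\frac{\lambda\varsigma}2+\frac{3\lambda^2}{8\varsigma}+\frac{\lambda y^2}4+\frac{3\varsigma y^4}8\Big).
\]
Integrating $(\varsigma^2y^3\Psi^4)'$ and $(\varsigma^3y\Psi^4)'$ gives
\begin{gather*}
\int\Psi^4(\varsigma^2y^4+4\varsigma^2Zy^3)=\int\Psi^4(6\varsigma^3-3\lambda\varsigma)y^2,\\
3\int\Psi^4\varsigma^3y^2=\int\Psi^4(2\varsigma^4-\lambda\varsigma^2-6\varsigma^3Zy)\le\frac{22}{15}\int\Psi^4\varsigma .
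\end{gather*}
Using the first identity to remove the term in $y^3$, we obtain
\begin{multline*}
-8c_*=\int\Psi^4\Big[\frac{\lambda^2}4+\frac{\lambda\varsigma}2+\frac{3\lambda^2}{8\varsigma}+2\lambda\varsigma Zy+\Big(\frac{3\varsigma}8-\frac{\varsigma^2}4\Big)y^4\\
+\Big(2\lambda\varsigma+\frac\lambda4+\varsigma^2-3\varsigma^3\Big)y^2\Big].
\end{multline*}
Recall that $\varsigma\le1$ and $\lambda\ge\frac8{15}$. The first three terms add up to at least $\frac49\varsigma$, the next two are non-negative, and the last is at least $-\frac45\varsigma^3y^2$. By the second identity,
\[
-8c_*\ge\Big(\frac49-\frac45\cdot\frac{22}{45}\Big)\int\Psi^4\varsigma=\frac4{75}\int\Psi^4\varsigma>0 .\qed
\]

\end{document}
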